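\documentclass[12pt,english,a4paper]{smfart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage{amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[subsection]
\newtheorem*{Theo*}{Theorem}
\newtheorem{Defi}[Theo]{Definition}
\newtheorem{Lemm}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Coro}[Theo]{Corollary}
\theoremstyle{remark}
\newtheorem{Rema}[Theo]{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qp}{{\mathbf{Q}_p}}
\newcommand{\Zp}{{\mathbf{Z}_p}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
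\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trdeg}{\operatorname{tr.deg}}
\newcommand{\dcris}{\mathbf{D}_{\mathrm{cris}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[$\Gamma$-factors and big exponential maps]
{$\Gamma$-factors and algebraic relations of big exponential maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Perrin-Riou's big exponential map compares the Iwasawa cohomology of a crystalline representation $V$ with $\dcris(V)$.
Its determinant is described by theorem $\delta(V)$ and the local $\varepsilon$-conjecture.
In this article, we determine all the algebraic relations among its matrix entries over the Iwasawa algebra.
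We show that they define a torsor under the group generated by the commutators of the monodromy group of $V$ with a matrix-valued $\Gamma$-factor.
For abelian varieties the transcendence degree is the dimension of the image of inertia, but in general it is larger.
As applications, we prove the algebraic independence of non-ordinary $p$-adic $L$-functions, and we bound the Selmer groups of some higher symmetric powers of modular forms in the cyclotomic tower.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction/Notation}
\label{1}

In \cite{Per94}, Perrin-Riou attached to a crystalline representation $V$ of $G_\Qp$ a big exponential map, which interpolates the Bloch-Kato exponential maps of the cyclotomic twists of $V$.
Up to an elementary factor, its inverse is the regulator $\calL_V$, which turns zeta elements into $p$-adic $L$-functions.
The source of $\calL_V$ is the Iwasawa cohomology $\rH^1_\Iw(\Qp,V)$, a module over the ring of bounded functions on the weight space.
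Its target consists of $\dcris(V)$-valued functions of logarithmic growth.
Thus the matrix $\Omega_V$ of $\calL_V$, often called the logarithm matrix, compares two rational structures over the fraction field $\calK$ of the Iwasawa algebra.
It plays the role of a period matrix in Iwasawa theory.

Much is known about the determinant of $\Omega_V$.
Let $h_1,\dots,h_d\geq 0$ be the Hodge-Tate weights of $V$, and let $\nabla$ be the logarithm on the weight space.
Theorem $\delta(V)$, a consequence of the reciprocity law \cite{Col98}, gives
\[ \det\Omega_V\in\calK^\times\cdot\prod_{i=1}^d\nabla(\nabla-1)\cdots(\nabla-h_i+1). \]
For the cyclotomic deformation of $V$, Kato's local $\varepsilon$-conjecture is an exact and integral form of this formula \cite{BB08}, \cite{LVZ15}.
Ishida and Nakamura \cite{IN23} proved for every de Rham $(\phi,\Gamma)$-module that the determinant of the big exponential map of \cite{Nak14}, corrected by such a product, carries the de Rham $\varepsilon$-isomorphisms of the associated $p$-adic differential equation to those of the module.

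Our main theorem concerns the whole matrix $\Omega_V$.
For complex periods, a formula for the determinant is only the first case of Grothendieck's period conjecture, which predicts all the algebraic relations among the entries.
We solve the corresponding problem for $\Omega_V$.

To state the result, we introduce a group.
Put $D=\dcris(V)$, with scalars extended to $\overline{\Q}_p$.
Let $G\subseteq\GL(D)$ be the Tannakian group of $D$.
It is isomorphic to the Zariski closure of the image of $G_\Qp$, and we write $I\subseteq G$ for the subgroup corresponding to inertia.
A cocharacter of $G$ splitting the Hodge filtration gives a decomposition $D=\bigoplus_h D_h$ indexed by the Hodge-Tate weights.
We define the $\Gamma$-factor $\Gamma_V(s)$ as the endomorphism of $D$ acting on $D_h$ by
\[ \frac{\Gamma(s+1)}{\Gamma(s+1-h)}=s(s-1)\cdots(s-h+1). \]
Let $\calG_V\subseteq\SL(D)$ be the algebraic group generated by the commutators
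\[ \Gamma_V(s)^{-1}\,g\,\Gamma_V(s)\,g^{-1}, \]
where $g$ runs over $G$ and $s$ over the values at which $\Gamma_V(s)$ is invertible.

\begin{Theo*}
Let $p$ be odd, and let $V$ be a crystalline representation of $G_\Qp$ whose Hodge-Tate weights are non-negative and not all zero.
Then the Zariski closure of $\Gamma_V(\nabla)^{-1}\Omega_V$ over $\calK(\nabla)$ is a torsor under $\calG_V$.
In particular,
\[ \trdeg_\calK\calK(\Omega_V)=1+\dim\calG_V. \]
\end{Theo*}

The group $\calG_V$ can be computed in the cases of main interest, and we obtain the following consequences.
\begin{enumerate}
\item The transcendence degree is at least $\dim I$.
Equality holds if $V$ has at most two distinct Hodge-Tate weights, for example if $V$ is the Tate module of an abelian variety with good reduction.
\item If inertia acts absolutely irreducibly on $V$ and the Hodge-Tate weights are pairwise distinct, then the $d^2$ entries of $\Omega_V$ are algebraically independent over $\calK$.
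In other words, $\delta(V)$ is the only relation over $\calK(\nabla)$.
\item Let $f$ be a newform of weight $\geq2$ and level prime to $p$, which is non-ordinary at $p$ with $a_p(f)\neq0$.
If the roots $\alpha,\beta$ of its Hecke polynomial are distinct, then the $p$-adic $L$-functions $L_p(f,\alpha)$, $L_p(f,\beta)$ and all their shifts by integers are algebraically independent over $\calK$.
\item In the situation of (2), every submodule of $\rH^1_\Iw(\Qp,V)$ is in general position with respect to the Bloch-Kato subgroups of almost all twists of a given weight.
Combined with results of Newton and Thorne, this shows that for non-ordinary $f$ with $a_p(f)\neq0$ and any odd $m$, the Bloch-Kato Selmer groups of $\Sym^{2m}V_f\otimes(\det V_f)^{-m}$ have bounded dimension in the cyclotomic $\Zp$-extension of $\Q$.
\end{enumerate}

We remark that (1) is the answer suggested by Grothendieck's conjecture, and (2) shows that this answer is wrong in general.
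For the $m$-th symmetric power of the representation attached to a form as in (3), the group $I$ has dimension $4$, whereas the transcendence degree is $(m+1)^2$.
The reason is that $\Gamma_V(s)$ is compatible with direct sums but not with tensor products.

The closest earlier results are the following.
\begin{itemize}
\item Logarithm matrices were constructed by Pollack \cite{Pol03} and Sprung \cite{Spr12} in rank two, and in higher rank by Lei, Loeffler and Zerbes \cite{LLZ10} and by B\"uy\"ukboduk and Lei \cite{BL17}.
Their elementary divisors are determined in \cite{LLZ11}.
\item The theorems on universal norms of Perrin-Riou \cite{Per00} and Berger \cite{Ber05} can be read as statements on the linear relations among the entries of $\Omega_V$.
The idea of comparing zeros with growth by means of weak admissibility comes from \cite{Per00}.
\item The variation of the Bloch-Kato subgroups was used to bound ranks at supersingular primes by Perrin-Riou \cite{Per90} for elliptic curves, and by Lei and Ponsinet \cite{LP20} for abelian varieties under further hypotheses.
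\item Papanikolas \cite{Pap08} proved a period conjecture for $t$-motives using the Galois theory of Frobenius difference equations.
\end{itemize}
We also use the formalism of difference Galois theory \cite{vdPS97}, but with different operators: the translations of the weight space by the characters of $p$-power order.
They preserve the image of $\calL_V$ up to $\calK$, and their constants are the rational functions of $\nabla$.
The main work is to identify the resulting Galois group.
Our results are limited to crystalline representations.
They cover unramified base fields by induction, but not general de Rham representations, and they give no new case of the local $\varepsilon$-conjecture itself.

The paper is arranged in the following way.
In section \ref{2}, we recall the regulator and describe its image.
In section \ref{3}, we study the group $\calG_V$ and prove the key result, Theorem \ref{key}, which relates its eigenvectors to Iwasawa cohomology.
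In section \ref{4}, we state and prove the main theorem, and then give the applications.

\textit{Notation.}
Let $p$ be an odd prime and put $C=\overline{\Q}_p$, with $|p|=p^{-1}$.
The letter $L$ denotes a finite extension of $\Qp$ in $C$.
Let $\Gamma=\Gal(\Qp(\mu_{p^\infty})/\Qp)$, let $\Delta$ be its torsion subgroup, and let $\chi$ be the cyclotomic character, whose Hodge-Tate weight is $1$.
We fix $\gamma\in\Gamma$ with $u\coloneqq\chi(\gamma)=1+p$.
For sequences of positive numbers, $a_n\asymp b_n$ means that $a_n/b_n$ and $b_n/a_n$ are bounded.
``Almost all'' means all but finitely many.
The degree of a rational function of $s$, possibly vector-valued, is the order of its pole at $\infty$.
A rational function is monic if it is a quotient of monic polynomials.
Representations of algebraic groups are algebraic and finite dimensional.

\section{Review of the theory of big exponential maps}
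\label{2}

In this section, we first collect some facts on functions of logarithmic growth.
Then we recall the regulator and characterize its image by conditions on zeros and growth.

\subsection{Tempered functions on the weight space}
\label{21}

We fix a character $\eta$ of $\Delta$.
The continuous characters $x:\Gamma\to C^\times$ with $x|_\Delta=\eta$ form an open unit disc $\calX$ with coordinate $X(x)=x(\gamma)-1$.
We write $\calO_x$ for the local ring at $x$, and put
\[ \nabla=\frac{\log(1+X)}{\log u}. \]
For $j\in\Z$, the fiber $\calX_j=\nabla^{-1}(j)$ consists of the characters $x=\chi^j\theta\in\calX$ with $\theta$ of finite order.
We write $p^{n(x)}$ for the conductor of $\theta$.
Only finitely many points of $\calX_j$ have a given value of $n(x)$.

Let $|\cdot|_n$ be the supremum norm on the disc $|X|\leq p^{-1/p^n}$.
It is multiplicative.
Let $\calH$ be the ring of analytic functions $f$ on $\calX$, defined over some $L$, such that $|f|_n=O(p^{rn})$ for some $r$.
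Let $\Lambda=\bigcup_L L\otimes_\Zp\Zp[[X]]$ be the subring of bounded functions.
We put
\[ \calF=\mathrm{Frac}(\calH),\quad \calK=\mathrm{Frac}(\Lambda),\quad F_0=C(\nabla),\quad F_1=\calK(\nabla). \]
The group $\Sigma=\mu_{p^\infty}$ acts on $\calX$ by $1+X\mapsto\zeta(1+X)$.
The function $\nabla$ is \'etale, and its fibers are the $\Sigma$-orbits.
Each element of $\Sigma$ preserves $|\cdot|_n$ for large $n$, so $\Sigma$ acts on $\calF$ and on $\calK$.

\begin{Lemm}\label{functions}
\begin{enumerate}
\item For $f\in\calF^\times$, the following are equivalent: $f\in\calK$; $f$ has finitely many zeros and poles; $f$ has finitely many poles and $|f|_n$ is bounded.
In this case $|f|_n\asymp1$.
\item We have $|\nabla|_n\asymp p^n$ and $|\sum a_i\nabla^i|_n=\max_i|a_i||\nabla|_n^i$ for $a_i\in C$.
The function $\nabla$ is transcendental over $\calK$.
\item We have $\calF^\Sigma=F_0$.
\end{enumerate}
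\end{Lemm}
\begin{proof}
After multiplying $f$ by a rational function of $X$, (1) follows from the Weierstrass preparation theorem and the fact that an analytic function without zeros on $\calX$ is bounded.

The first estimate in (2) is read off from the series of the logarithm, and together with (1) it gives the transcendence.
The formula holds because $\nabla$ maps the disc defining $|\cdot|_n$ onto the disc of radius $|\nabla|_n$ around $0$.

We prove (3).
Let $g\in\calH$ be non-zero with $|g|_n=O(p^{rn})$.
If $P$ is a polynomial and $g/P(\nabla)$ is analytic, then $|g/P(\nabla)|_n$ is non-decreasing, so $\deg P\leq r$.
Hence $g$ vanishes on only finitely many whole fibers of $\nabla$.
The divisor of a non-zero $f\in\calF^\Sigma$ is $\Sigma$-stable, so it is the divisor of some $R\in F_0^\times$.
Then $f/R$ lies in $\calK$ and is constant on an infinite set.
Therefore it is constant.
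\end{proof}

For $j\in\Z$, $N\geq1$ and $a\in\Z/N\Z$, we define the following variant of Pollack's half logarithms:
\[ \ell_{j,a}=\prod_{n\geq2,\ n\equiv a \bmod N}\frac{\Phi_{p^{n-1}}(u^{-j}(1+X))}{p}, \]
where $\Phi_{p^m}$ is the cyclotomic polynomial.
The zeros of $\ell_{j,a}$ are simple, and they are the points $x\in\calX_j$ with $n(x)\geq2$ and $n(x)\equiv a$.
Since $\Phi_{p^m}(1+X)$ is an Eisenstein polynomial, $|\Phi_{p^m}(1+X)/p|_n$ equals $p^{1-(p-1)p^{m-1-n}}$ for $m\leq n$ and $1$ for $m>n$.
Thus
\begin{equation}\label{partial}
|\ell_{j,a}|_n\asymp p^{n/N}.
\end{equation}

\subsection{The period matrix}
\label{22}

Let $V$ be a crystalline $L$-representation of $G_\Qp$ of dimension $d$, with Hodge-Tate weights $0\leq h_1\leq\dots\leq h_d$.
We put
\[ D=C\otimes_L\dcris(V),\qquad J=\{0,1,\dots,h_d-1\}. \]

Let $G\subseteq\GL(D)$ be the automorphism group of the fiber functor $C\otimes_L\dcris$ on the Tannakian category generated by $V$.
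The Frobenius $\phi$ is an element of $G$.
By \cite[IV.2]{Saa72}, the Hodge filtration is split by a cocharacter $\mu$ of $G$, which is unique up to conjugation.
For a representation $E$ of $G$ and a real number $w$, we write $E_w$ for the $\mu$-weight space of weight $w$, and $E_{\leq w}$ for the sum of those of weight $\leq w$.
We normalize $\mu$ so that $\Fil^{-w}E=E_{\leq w}$.

\begin{Defi}
Let $\Gamma_V(s)$ be the endomorphism of $D$ acting on $D_h$ by $s(s-1)\cdots(s-h+1)$.
For $g\in G$ and $n\in\Z$, we put
\[ \Gamma^g(s)=g\Gamma_V(s)g^{-1},\qquad \Gamma^{(n)}(s)=\phi^n\Gamma_V(s)\phi^{-n}. \]
\end{Defi}

The regulator $\calL_V$ is the map $1-\phi$ on the $\psi$-invariants of the Wach module of $V$, followed by the Mellin transform.
It is defined on a submodule $\rH^1_\Iw(\Qp,V)_0$ of $\rH^1_\Iw(\Qp,V)$ with torsion quotient.
From now on we take $\eta$-components, so that both modules have rank $d$ and $\calL_V(z)$ is a $D$-valued analytic function on $\calX$.
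For $h\geq h_d$, the big exponential map is $\nabla(\nabla-1)\cdots(\nabla-h+1)\calL_V^{-1}$, so the entries of the two maps generate the same field over $F_1$.
We use the following known properties.

\begin{Theo}\label{regulator}
\begin{enumerate}
\item Let $j\geq0$ and $x\in\calX_j$ with $n(x)\geq1$.
The dual exponential map identifies $\rH^1(\Qp,V(x^{-1}))/\rH^1_f$ with $\Fil^{-j}D$.
If $z_x$ denotes the specialization of $z$ at $x$, then
\[ \calL_V(z)(x)=c_x\,\phi^{n(x)}\exp^*(z_x) \]
with a constant $c_x\neq0$ independent of $z$.
\item The determinant of $\calL_V$ lies in $\calK^\times\cdot\det\Gamma_V(\nabla)$.
\item For each $z$, the sequence $|\phi^{-n}\calL_V(z)|_n$ is bounded.
\end{enumerate}
\end{Theo}
\begin{proof}
For (1), see \cite[Appendix B]{LZ14} and \cite[Section 3.1]{LVZ15}.
Assertion (2) is theorem $\delta(V)$ up to $\calK^\times$; see \cite{Col98} and \cite[Theorem 2.10]{LLZ11}.

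Assertion (3) is the usual statement that the component of $\calL_V(z)$ on which the eigenvalues of $\phi$ have absolute value $p^r$ has order $r$; see \cite[Section 4]{LZ14}.
We recall the reason.
Let $P(T)$ be the matrix expressing a basis of the Wach module $\mathbf{N}$ of a lattice in a basis of $D$.
The inclusion $\mathbf{N}\subseteq\phi^*\mathbf{N}$ gives $P(T)=\phi^n\cdot P((1+T)^{p^n}-1)\cdot Q_n(T)$ with $Q_n$ integral.
Hence $\phi^{-n}P$ is bounded on $|T|\leq p^{-1/p^n}$ uniformly in $n$.
Restriction to $\Z_p^\times$ and the Mellin transform preserve the order of a distribution.
\end{proof}

We choose a basis of $D$ and $d$ linearly independent elements of $\rH^1_\Iw(\Qp,V)_0$.
The matrix of $\calL_V$ is then an element
\[ \Omega=\Omega_V\in\GL(D)(\calF) \]
with entries in $\calH$.
Other choices multiply it on the right by an element of $\GL(D)(\calK)$.
For a representation $E$ of $\GL(D)$, we put
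\[ M(E)=\Omega\cdot(\calK\otimes_CE)\subseteq\calF\otimes_CE. \]
Thus $M(D)$ is the $\calK$-span of the image of $\calL_V$, and $M(E)$ is the corresponding tensor construction over $\calK$.
For descriptions of the image of $\calL_V$ of the following kind, compare \cite{Per00} and \cite{LLZ11}.

\begin{Prop}\label{image}
\begin{enumerate}
\item For $j\in J$ and almost all $x\in\calX_j$, we have $\Gamma^{(n(x))}(\nabla)^{-1}\Omega\in\GL(D)(\calO_x)$.
For almost all $x\notin\bigcup_{j\in J}\calX_j$, we have $\Omega\in\GL(D)(\calO_x)$.
\item An element $y\in\calF\otimes E$ lies in $M(E)$ if and only if the following conditions hold.
\begin{itemize}
\item[(a)] For $j\in J$, the vector $\Gamma^{(n(x))}(\nabla)^{-1}y$ is regular at almost all $x\in\calX_j$, and $y$ is regular at almost all the other points.
\item[(b)] The sequence $|\phi^{-n}y|_n$ is bounded.
\end{itemize}
\item The space $M(E)$ is stable under $\Sigma$.
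In particular, for $\tau\in\Sigma$ we have $\tau(\Omega)=\Omega B_\tau$ with $B_\tau\in\GL(D)(\calK)$.
\end{enumerate}
\end{Prop}
\begin{proof}
Let $j\in J$ and $x\in\calX_j$ with $n=n(x)\geq1$.
By Theorem \ref{regulator}(1), the columns of $\phi^{-n}\Omega(x)$ lie in $D_{\leq j}$.
At $x$, the scalar by which $\Gamma_V(\nabla)$ acts on $D_h$ is a unit for $h\leq j$ and has a simple zero for $h>j$.
Hence $\Gamma_V(\nabla)^{-1}\phi^{-n}\Omega$ is regular at $x$.
Now (1) follows from Theorem \ref{regulator}(2).

By weak admissibility we have $|\det\phi|=p^{h_1+\dots+h_d}$, so that $|\det(\phi^{-n}\Omega)|_n\asymp1$.
By Theorem \ref{regulator}(3), both $|\phi^{-n}\Omega|_n$ and $|\Omega^{-1}\phi^n|_n$ are therefore bounded.
Thus (a) says that $\Omega^{-1}y$ has finitely many poles, and (b) says that $|\Omega^{-1}y|_n$ is bounded.
Lemma \ref{functions}(1) gives (2).

Finally, $\tau\in\Sigma$ fixes $\nabla$, preserves $|\cdot|_n$ for large $n$, and satisfies $n(\tau x)=n(x)$ for almost all $x\in\calX_j$.
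Hence it preserves (a) and (b).
\end{proof}

\section{The group attached to the $\Gamma$-factor}
\label{3}

In this section, we first record a consequence of weak admissibility.
Then we define the group $\calG_V$, compute it in several cases, and characterize its eigenvectors in terms of the spaces $M(E)$.

\subsection{A consequence of weak admissibility}
\label{31}

Every representation $E$ of $G$ is a weakly admissible filtered $\phi$-module.
Thus a $\phi$-stable subspace $W$ satisfies $t_H(W)\leq t_N(W)$, and equality holds if and only if $W$ is stable under $G$ (see \cite{CF00}).
On the regular representation of $G/G^0$, the filtration is trivial and $\phi$ has finite order, so every $\phi$-stable subspace is $G$-stable.
It follows that
\begin{equation}\label{components}
G=G^0\cdot\phi^\Z.
\end{equation}

\begin{Lemm}\label{admissible}
Let $E$ be a representation of $G$, and $(w_n)_{n\in\Z}$ a sequence of real numbers of period $N$.
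Let $W\subseteq E$ be a non-zero $\phi^N$-stable subspace such that $W\subseteq\phi^nE_{\leq w_n}$ for all $n$.
Then
\[ |\det(\phi^N\mid W)|\leq p^{(w_1+\dots+w_N)\dim W}. \]
Equality holds if and only if $W$ is $G^0$-stable and $W\subseteq\phi^nE_{w_n}$ for all $n$.
\end{Lemm}
\begin{proof}
Let $A$ be the $\phi$-module with basis $(a_n)_{n\in\Z/N\Z}$, Frobenius $\phi(a_n)=a_{n-1}$ and trivial filtration.
Let $\widetilde G$ be the Tannakian group of $D\oplus A$.
Its identity component is $G^0$, acting trivially on $A$.
The subspace
\[ W'=\bigoplus_{n\in\Z/N\Z}\phi^{-n}W\otimes a_n\subseteq E\otimes A \]
is $\phi$-stable, and we have
\[ -(w_1+\dots+w_N)\dim W\leq t_H(W')\leq t_N(W')=v_p(\det(\phi^N\mid W)). \]
This proves the inequality.
By \eqref{components} for $\widetilde G$, the second sign is an equality if and only if $W$ is $G^0$-stable.
In that case each $\phi^{-n}W$ is graded by $\mu$, and the first sign is an equality if and only if $\phi^{-n}W\subseteq E_{w_n}$ for all $n$.
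\end{proof}

\subsection{The group $\calG_V$}
\label{32}

\begin{Defi}
We define $\calG=\calG_V$ as the smallest algebraic subgroup of $\GL(D)$ containing $\Gamma_V(s)^{-1}\Gamma^g(s)$ for all $g\in G$ and $s\in C\setminus J$.
\end{Defi}

The group $\calG$ lies in $\SL(D)$, and it is also generated by the elements $\Gamma^{g'}(s)^{-1}\Gamma^g(s)$.
Hence it is normalized by $G$ and does not depend on the choice of $\mu$.

Let $E$ be a representation of $\GL(D)$.
For a character $\kappa$ of $\calG$, let $E^\kappa$ be the $\kappa$-eigenspace, and assume $E^\kappa\neq0$.
Since $G$ permutes the finitely many such characters, the stabilizer $G_\kappa$ of $\kappa$ is a closed subgroup of finite index.
It contains $G^0$ and preserves $E^\kappa$.
In particular, $E^\kappa$ is graded by $\mu$.
For $g\in G$, we put $R_g(s)=\kappa(\Gamma_V(s)^{-1}\Gamma^g(s))$.
This is a rational function whose zeros and poles lie in $J$, and
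\begin{equation}\label{eigen}
\Gamma^g(s)e=R_g(s)\Gamma_V(s)e\qquad(e\in E^\kappa).
\end{equation}

\begin{Lemm}\label{characters}
\begin{enumerate}
\item The function $R_g$ is monic, and $E^\kappa\cap E_w=E^\kappa\cap gE_{w+\deg R_g}$ for all $w$.
\item We have $R_{g'g}=R_g$ for $g'\in G_\kappa$ and $g\in G$.
\end{enumerate}
\end{Lemm}
\begin{proof}
As $s\to\infty$, we have $\Gamma_V(s)=(1+O(s^{-1}))\mu(s)$.
Hence, for a non-zero $e\in E$, the leading term of $\Gamma^g(s)e$ is $s^{w'}e'$, where $w'$ is the highest $g\mu g^{-1}$-weight occurring in $e$ and $e'$ is the corresponding component.
Take $e\in E^\kappa\cap E_w$.
By \eqref{eigen}, we have $w'=w+\deg R_g$ and $e'=ce$, where $c$ is the leading coefficient of $R_g$.
Thus $e$ is homogeneous for $g\mu g^{-1}$, and $c=1$.
Since $E^\kappa$ is the sum of the spaces $E^\kappa\cap E_w$, this proves (1).

For $g'\in G_\kappa$, the identity
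\[ \Gamma_V^{-1}\Gamma^{g'g}=\Gamma_V^{-1}\Gamma^{g'}\cdot g'(\Gamma_V^{-1}\Gamma^g)g'^{-1} \]
gives $R_{g'g}=R_{g'}R_g$.
By \eqref{eigen}, the orders of $R_g$ at the points of $J$ are bounded independently of $g$.
Hence $g'\mapsto R_{g'}$ is a homomorphism with finite image into the torsion-free group of monic rational functions, and so it is trivial.
\end{proof}

Let $I$ be the subgroup of $G$ generated by the conjugates of $\mu$.
It is connected.
A crystalline representation is unramified if and only if its Hodge-Tate weights are zero, so $I$ corresponds to the Zariski closure of the image of inertia.
Let $G^\flat$ be the algebraic group generated by the elements $\mu(t)^{-1}g\mu(t)g^{-1}$ for $g\in G$ and $t\in C^\times$.
It is a normal subgroup of $G$ contained in $\SL(D)$, and $I=G^\flat\cdot\mu(\mathbf{G}_m)$.
If $h_d>0$, then $\det\mu$ is non-trivial and $\dim I=\dim G^\flat+1$.

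\begin{Prop}\label{compute}
\begin{enumerate}
\item We have $G^\flat\subseteq\calG$, with equality if $V$ has at most two distinct Hodge-Tate weights.
\item Let $Y\in\Lie G^\flat$ have $\mu$-weight $a>0$, and write $Y=\sum_hY_h$ with $Y_h:D_h\to D_{h+a}$.
Then every $Y_h$ lies in $\Lie\calG$.
\item If $I$ acts irreducibly on $D$ and the Hodge-Tate weights are pairwise distinct, then $\calG=\SL(D)$.
\end{enumerate}
\end{Prop}
\begin{proof}
By Chevalley's theorem, $\calG$ is the stabilizer in $\GL(D)$ of a line in some $E^\kappa$.
By Lemma \ref{characters}(1), the element $\mu(t)^{-1}g\mu(t)g^{-1}$ acts on $E^\kappa$ by the scalar $t^{\deg R_g}$.
Hence $G^\flat\subseteq\calG$.
If there are at most two weights, then each invertible $\Gamma_V(s)$ is a scalar multiple of some $\mu(t)$, which gives the opposite inclusion.

For $g\in G^\flat$, the element $\Gamma_V(s)^{-1}g\Gamma_V(s)=\Gamma_V(s)^{-1}\Gamma^g(s)\cdot g$ lies in $\calG$.
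Therefore $\Lie\calG$ contains
\[ \Gamma_V(s)^{-1}Y\Gamma_V(s)=\sum_h\frac{Y_h}{(s-h)(s-h-1)\cdots(s-h-a+1)} \]
for all $s\notin J$.
The coefficients are linearly independent functions of $s$, since their smallest poles are distinct.
This proves (2).

We prove (3), assuming $d\geq2$.
The connected irreducible group $I$ is reductive, and its derived group is irreducible and lies in $G^\flat$.
Thus $\Lie\calG$ is an irreducible subalgebra of $\mathfrak{sl}(D)$, and so it is semisimple.
Let $e_1,\dots,e_d$ be a basis with $e_i\in D_{h_i}$, and let $\mathfrak{n}\subseteq\Lie G^\flat$ be the part of $\Lie I$ of positive $\mu$-weight.
By irreducibility, $e_1$ generates $D$ under $\mathfrak{n}$.
By (2), $\Lie\calG$ contains the elementary matrix at every position where some element of $\mathfrak{n}$ has a non-zero entry.

An irreducible semisimple subalgebra containing a nilpotent element of rank one is $\mathfrak{sl}(D)$ or the Lie algebra of a symplectic form \cite[Chapter 1]{Katz90}.
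In the second case, $\mu$ preserves the form up to scalars, so $e_i$ pairs only with $e_{d+1-i}$.
The only elementary matrices in this Lie algebra are then antidiagonal.
Hence $\mathfrak{n}$ preserves $Ce_1+Ce_d$, which forces $d=2$.
In all cases $\Lie\calG=\mathfrak{sl}(D)$.
\end{proof}

\subsection{Eigenvectors and Iwasawa cohomology}
\label{33}

The following theorem is the key to our main result.

\begin{Theo}\label{key}
Let $E$ be a representation of $\GL(D)$, and let $v\in C(s)\otimes E$ be non-zero.
The following are equivalent.
\begin{enumerate}
\item There exists $f\in\calF^\times$ such that $f\cdot v(\nabla)\in M(E)$.
\item There exists an eigenvector $e\in E$ of $\calG$ such that $v\in C(s)^\times\cdot\Gamma_V(s)e$.
\end{enumerate}
\end{Theo}

\begin{proof}
Both directions use the following construction.
Let $(R_n)_{n\in\Z}$ be a sequence of period $N$ of monic rational functions whose zeros and poles lie in $J$.
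We put
\[ f_R=\prod_{j\in J}\ \prod_{a\in\Z/N\Z}\ell_{j,a}^{\,\ord_jR_a},\qquad r=\frac1N\sum_{a=1}^N\deg R_a. \]
Then $f_R$ is a unit outside $\bigcup_{j\in J}\calX_j$, and $f_R/R_{n(x)}(\nabla)$ is a unit at almost all points $x$ of this set.
By \eqref{partial}, we have $|f_R|_n\asymp p^{nr}$.

First we prove that (2) implies (1).
Let $e\in E^\kappa$, choose $N\geq1$ with $\phi^N\in G_\kappa$, and put $R_n=R_{\phi^n}$.
This sequence has period $N$ by Lemma \ref{characters}(2).
We show that $y=f_R\,\Gamma_V(\nabla)e$ lies in $M(E)$.
By linearity, we may assume that $e$ lies in $W=E^\kappa\cap E_w$ for some $w$.
By \eqref{eigen}, we have
\[ \Gamma^{(n)}(\nabla)^{-1}y=f_R\,R_n(\nabla)^{-1}e, \]
which gives condition (a) of Proposition \ref{image}.

By Lemma \ref{characters}, the space $W$ is $G_\kappa$-stable and lies in $\phi^nE_{w_n}$, where $w_n=w+\deg R_n$.
We apply the equality of Lemma \ref{admissible} to $W$, and the inequality to the eigenlines of $\phi^N$ in $W$.
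It follows that all the eigenvalues of $\phi^N$ on $W$ have absolute value $p^{N(w+r)}$.
Hence $|\phi^{-n}e|\asymp p^{-n(w+r)}$.
Now
\[ \phi^{-n}y=f_R\,R_n(\nabla)^{-1}\,\Gamma_V(\nabla)\phi^{-n}e,\qquad \phi^{-n}e\in E_{w_n}. \]
Since $r-\deg R_n+w_n-(w+r)=0$, the sequence $|\phi^{-n}y|_n$ is bounded.
This is condition (b).

Next we prove that (1) implies (2), in three steps.

\textit{Step 1: the function $f$.}
We may assume that $v$ is a polynomial without zeros.
The non-zero vector $\Omega^{-1}f\,v(\nabla)\in\calK\otimes E$ is regular and non-zero at almost all points.
By Proposition \ref{image}(1), the function $f$ is a unit at almost all points outside $\bigcup_{j\in J}\calX_j$.
For $j\in J$ and almost all $x\in\calX_j$, it satisfies
\[ \ord_xf=d_j(n(x)),\qquad d_j(n)\coloneqq-\ord_{s=j}\bigl(\Gamma_V(s)^{-1}\phi^{-n}v(s)\bigr). \]
The sequence $d_j(n)$ is bounded, because $v(j)\neq0$.
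The Laurent coefficients of $\Gamma_V(s)^{-1}\phi^{-n}v(s)$ at $s=j$ are linear recurrence sequences in $n$.
By the Skolem-Mahler-Lech theorem \cite{Lec53}, the set of zeros of such a sequence is eventually periodic.
Hence $d_j(n)$ is eventually periodic.

Let $(R_n)_{n\in\Z}$ be the periodic sequence equal to $\prod_{j\in J}(s-j)^{d_j(n)}$ for large $n$, and let $N$ be a period.
Then $f/f_R$ has finitely many zeros and poles, so it lies in $\calK^\times$.
We may therefore assume $f=f_R$.

\textit{Step 2: the weights.}
Let $\calV$ be the $C$-vector space of all $v'\in C(s)\otimes E$ such that $f\,v'(\nabla)\in M(E)$.
By Proposition \ref{image}(2), it is defined by the conditions
\begin{itemize}
\item[(a$'$)] $R_n(s)\Gamma^{(n)}(s)^{-1}v'(s)$ is a polynomial for all large $n$;
\item[(b$'$)] $|\phi^{-n}v'(\nabla)|_n=O(p^{-nr})$.
\end{itemize}
Both conditions are preserved by $\phi^N$.
Hence the components $v_\alpha$ of $v$ in the generalized eigenspaces of $\phi^N$ belong to $\calV$.

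Fix an eigenvalue $\alpha$ with $v_\alpha\neq0$, and write $|\alpha|=p^{N\lambda}$.
Let $\calU\subseteq\calV$ be the finite dimensional space spanned by the $\phi^{Ni}v_\alpha$ for $i\in\Z$.
Since $\phi^N\calU=\calU$, condition (a$'$) holds on $\calU$ for every $n\in\Z$.
If $e'$ is the leading coefficient of a non-zero $v'\in\calU$, then $|\phi^{-n}e'|\asymp p^{-n\lambda}$.
Thus Lemma \ref{functions}(2) and (b$'$) give
\begin{equation}\label{degree}
\deg v'\leq\lambda-r.
\end{equation}
We put $w_n=\lambda-r+\deg R_n$, so that $w_1+\dots+w_N=N\lambda$.

Let $S\subseteq\GL(D)$ be the torus of the elements acting by a scalar on each $D_h$.
It contains $\mu$ and $\Gamma_V(s)$.
Each weight space of $\phi^nS\phi^{-n}$ in $E$ lies in some $\phi^nE_w$, and $\Gamma^{(n)}(s)$ acts on it by a monic rational function of degree $w$.
By (a$'$), the component of $v'$ in this weight space is zero or has degree at least $w-\deg R_n$.
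By \eqref{degree}, it is zero when $w>w_n$.
Hence every element of $\calU$ takes values in $\phi^nE_{\leq w_n}$.

Choose a finite dimensional subspace $B\subseteq C(s)$ with $\calU\subseteq B\otimes E$, and regard $B\otimes E$ as a sum of copies of $E$.
We have shown that $\calU$ satisfies the hypothesis of Lemma \ref{admissible}.
Moreover, $|\det(\phi^N\mid\calU)|=p^{N\lambda\dim\calU}$, so we are in the case of equality.
Therefore $\calU$ is $G^0$-stable and its elements take values in $\phi^nE_{w_n}$.
In particular, $\lambda-r$ is an integer.

\textit{Step 3: the eigenvector.}
For $v'\in\calU$, the polynomial in (a$'$) now has degree at most $\deg R_n-w_n+\lambda-r=0$.
Thus it is equal to its value at $\infty$, which is
\[ e(v')\coloneqq\bigl(s^{r-\lambda}v'(s)\bigr)\big|_{s=\infty}. \]
This vector does not depend on $n$.
We obtain $\Gamma^{(n)}(s)e(v')=R_n(s)v'(s)$ for all $n$ and all $v'\in\calU$.
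For $g\in G^0$, we apply this to $v'=g^{-1}v_\alpha$, for which $e(v')=g^{-1}e(v_\alpha)$.
Summing over $\alpha$ and putting $e=\sum_\alpha e(v_\alpha)$, we get
\[ \Gamma^{g\phi^n}(s)e=R_n(s)v(s)\qquad(g\in G^0,\ n\in\Z). \]
In particular, $v=R_0^{-1}\Gamma_Ve$ and $\Gamma_V^{-1}\Gamma^{g\phi^n}e=(R_n/R_0)e$.
By \eqref{components}, the vector $e$ is an eigenvector of $\calG$.
\end{proof}

\section{Algebraic relations of big exponential maps}
\label{4}

In this section, we first state the main result and its corollary.
The next two subsections contain the proof, and the last two contain the applications.

\subsection{Statement of main result}
\label{41}

We keep the notation of subsection \ref{22}.
Let $Z\subseteq\GL(D)_{F_1}$ be the Zariski closure of $\Omega$ over $F_1=\calK(\nabla)$.
Its ideal consists of all the algebraic relations over $F_1$ among the entries of $\Omega$.
We put
\[ H=\Gamma_V(\nabla)\cdot\calG_{F_0}\cdot\Gamma_V(\nabla)^{-1}\subseteq\GL(D)_{F_0}. \]

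\begin{Theo}\label{main}
We have $Z_\calF=H_\calF\cdot\Omega$.
Equivalently, the Zariski closure of $\Gamma_V(\nabla)^{-1}\Omega$ over $F_1$ is a left torsor under $\calG_V$.
\end{Theo}

\begin{Coro}\label{trdeg}
Assume $h_d>0$.
Then
\[ \trdeg_\calK\calK(\Omega_V)=1+\dim\calG_V\geq\dim I. \]
Equality holds on the right if $V$ has at most two distinct Hodge-Tate weights.
If inertia acts absolutely irreducibly on $V$ and the Hodge-Tate weights are pairwise distinct, then the entries of $\Omega_V$ are algebraically independent over $\calK$.
\end{Coro}
\begin{proof}
The function $\nabla$ is transcendental over $\calK$, and it is algebraic over $\calK(\Omega)$ by Theorem \ref{regulator}(2).
Hence the transcendence degree is $1+\dim Z$.
The assertions follow from Theorem \ref{main} and Proposition \ref{compute}.
\end{proof}

\begin{Rema}
Applied to a direct sum, Theorem \ref{main} gives the relations among the matrices of several representations.
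Other branches give nothing new: in terms of the coordinate $X$, the conditions of Proposition \ref{image}(2) do not depend on $\eta$.
\end{Rema}

We shall prove Theorem \ref{main} as follows.
In subsection \ref{42}, we show that $Z$ is a torsor under some group, and we describe the lines stable under this group.
In subsection \ref{43}, we identify the group by means of Theorem \ref{key}.

\subsection{Reduction to stable lines}
\label{42}

The arguments of this subsection are standard in Picard-Vessiot theory.
We give them in full, because the field of constants $F_0$ is not algebraically closed.
We use the following form of descent.
If $A$ is an $F_0$-vector space, then every $\Sigma$-stable $\calF$-subspace of $\calF\otimes_{F_0}A$ is defined over $F_0$.
Indeed, fix a basis of $A$.
The subspace is spanned by its vectors of minimal support having one coordinate equal to $1$.
Such a vector is $\Sigma$-invariant, and Lemma \ref{functions}(3) applies.

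\begin{Prop}\label{torsor}
\begin{enumerate}
\item There exists an algebraic subgroup $H'\subseteq\GL(D)_{F_0}$ such that $Z_\calF=H'_\calF\cdot\Omega$.
\item Let $E$ be a representation of $\GL(D)$.
A subspace $W\subseteq F_0\otimes E$ is stable under $H'$ if and only if $\Omega^{-1}(\calF\otimes_{F_0}W)$ is defined over $F_1$.
\end{enumerate}
\end{Prop}
\begin{proof}
For $\tau\in\Sigma$, the conjugate $\tau(Z)$ is the Zariski closure of $\tau(\Omega)=\Omega B_\tau$, which is $ZB_\tau$.
Hence the ideal of $Z_\calF\Omega^{-1}$ is $\Sigma$-stable.
By descent, $Z_\calF\Omega^{-1}=H'_\calF$ for a closed subscheme $H'\subseteq\GL(D)_{F_0}$.
It contains $1$, and it is geometrically reduced because $Z$ is.

Let $F'/F_0$ be a finite extension and $g\in H'(F')$.
Then $g\Omega$ is a point of $Z$ with values in $\calF\otimes_{F_0}F'$.
Let $\mathfrak{a}$ be the ideal of $Z$.
By flatness, the ideal of the functions over $F_1\otimes_{F_0}F'$ which vanish at $\Omega$ is $\mathfrak{a}\otimes_{F_0}F'$.
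For $P\in\mathfrak{a}$, the function $z\mapsto P(gz)$ lies in this ideal.
Thus $gZ\subseteq Z$, and so $gH'\subseteq H'$.
A closed submonoid of an algebraic group is a subgroup, which proves (1).

Suppose that $\Omega^{-1}(\calF\otimes W)=\calF\otimes W_1$ with $W_1\subseteq F_1\otimes E$.
The condition $zW_1\subseteq F_1\otimes W$ is closed, is defined over $F_1$, and holds at $z=\Omega$.
Hence it holds on $Z$, and $W$ is $H'$-stable.
Conversely, if $W$ is $H'$-stable, then the $F_1$-morphism $z\mapsto z^{-1}W$ from $Z$ to a Grassmannian becomes constant over $\calF$.
Its image is therefore an $F_1$-rational point.
\end{proof}

\subsection{Proof of the main theorem}
\label{43}

It remains to show $H'=H$.

By Chevalley's theorem, $\calG$ is the stabilizer of a line $Ce$ in a representation $E$ of $\GL(D)$.
Then $H$ is the stabilizer of $F_0\cdot\Gamma_V(\nabla)e$.
By Theorem \ref{key}, the line $\calF\cdot\Gamma_V(\nabla)e$ contains a non-zero element of $M(E)$.
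Proposition \ref{torsor}(2) gives $H'\subseteq H$.

Similarly, $H'$ is the stabilizer of a line $F_0v\subseteq F_0\otimes E$ for some $E$.
By Proposition \ref{torsor}(2), we can write
\[ fv=\Omega m,\qquad f\in\calF^\times,\quad m=\sum_{i=0}^b\nabla^im_i,\quad m_i\in\calK\otimes E. \]
We may assume that $m$ is primitive, that is, its coordinates have no common factor in the polynomial ring $\calK[\nabla]$.
Applying $\tau\in\Sigma$, which fixes $v$, we get
\[ B_\tau\,\tau(m)=\frac{\tau(f)}{f}\,m. \]
The left hand side is again a primitive vector over $\calK[\nabla]$, so $\tau(f)/f\in\calK^\times$.
Comparing the coefficients of $\nabla^i$, we obtain $\tau(\Omega m_i)=(\tau(f)/f)\,\Omega m_i$.
Hence $v_i=f^{-1}\Omega m_i$ is $\Sigma$-invariant and lies in $F_0\otimes E$.

Now the vector $(v_0,\dots,v_b)$ satisfies condition (1) of Theorem \ref{key} for $E^{\oplus(b+1)}$.
Thus there exist $R\in F_0^\times$, a single character $\kappa$ of $\calG$, and vectors $e_i\in E^\kappa$ such that $v_i=R\,\Gamma_V(\nabla)e_i$ for all $i$.
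Therefore
\[ v=\sum_i\nabla^iv_i=R\,\Gamma_V(\nabla)\sum_i\nabla^ie_i \]
spans an $H$-stable line.
This gives $H\subseteq H'$ and proves Theorem \ref{main}. \qed

\subsection{Application to $p$-adic $L$-functions}
\label{44}

Let $f$ be a newform of weight $k\geq2$, character $\varepsilon_f$ and level prime to $p$, with coefficients embedded in $C$.
We assume
\begin{equation}\label{nonord}
0<|a_p(f)|<1.
\end{equation}
Let $V_f$ be its Galois representation, normalized to have Hodge-Tate weights $0$ and $k-1$.
The eigenvalues of $\phi$ are $\alpha^{-1}$ and $\beta^{-1}$, where $\alpha,\beta$ are the roots of $X^2-a_p(f)X+\varepsilon_f(p)p^{k-1}$.

\begin{Lemm}\label{modular}
For $V=V_f|_{G_\Qp}$, we have $I=\GL_2$ and $G^\flat=\SL_2$.
\end{Lemm}
\begin{proof}
The valuations of $\alpha$ and $\beta$ lie strictly between $0$ and $k-1$, so $G$ is irreducible.
If the normal subgroup $I$ were reducible, then it would preserve exactly two lines, namely the eigenlines of $\mu$.
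By \eqref{components}, $\phi$ would exchange them, contradicting $a_p(f)\neq0$.
Thus $I$ is connected and irreducible with non-trivial determinant.
\end{proof}

\begin{Rema}
By Corollary \ref{trdeg}, the $(m+1)^2$ entries of $\Omega_{\Sym^mV_f}$ are algebraically independent over $\calK$ for $m\geq1$.
For $m\geq2$, they are therefore not all algebraic over $\calK(\Omega_{V_f})$.
\end{Rema}

When $\alpha\neq\beta$, we write $L_p(f,\alpha),L_p(f,\beta)\in\calH$ for the $\eta$-components of the two $p$-adic $L$-functions of $f$.
Let $\Tw$ be the substitution $1+X\mapsto u^{-1}(1+X)$.
It preserves $\calK$ and sends $\nabla$ to $\nabla-1$.

\begin{Theo}\label{Lfunctions}
Let $f_1,\dots,f_t$ be newforms as above, satisfying \eqref{nonord} and $\alpha_i\neq\beta_i$.
Assume that the pairs $(k_i,\ a_p(f_i)^2/\varepsilon_{f_i}(p))$ are pairwise distinct.
Then the functions
\[ \Tw^jL_p(f_i,\alpha_i),\quad \Tw^jL_p(f_i,\beta_i)\qquad(1\leq i\leq t,\ j\in\Z) \]
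are algebraically independent over $\calK(\nabla)$.
\end{Theo}
\begin{proof}
Applying a power of $\Tw$, it suffices to treat $0\leq j\leq b$ for each $b$.
Put $V_i=V_{f_i}|_{G_\Qp}$ and $V=\bigoplus_i\bigoplus_{j=0}^bV_i(j)$, and let $D_{i,j}$ be the summand of $D$ attached to $V_i(j)$.

We first compute $\calG_V$.
The algebra $\Lie G^\flat$ lies in $\prod_i\mathfrak{sl}_2$, where the $i$-th factor acts diagonally on the $D_{i,j}$.
It surjects onto each factor by Lemma \ref{modular}.
Suppose that it does not surject onto the product of the factors $i\neq i'$.
Then its image is the graph of an isomorphism between the two adjoint representations, which is $G$-equivariant because $G^\flat$ is normal.
Comparing $\mu$ and $\phi$, we get $k_i=k_{i'}$ and $\alpha_i/\beta_i=(\alpha_{i'}/\beta_{i'})^{\pm1}$, contrary to the assumption.
A subalgebra of a product of simple Lie algebras which surjects onto every pair of factors is the whole product.
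Hence $\Lie G^\flat=\prod_i\mathfrak{sl}_2$.

Apply Proposition \ref{compute}(2) to the element of positive weight in the $i$-th factor.
Its blocks are its restrictions to the individual summands $D_{i,j}$.
Conjugating them by $G^\flat$, we see that $\Lie\calG_V$ contains each $\mathfrak{sl}(D_{i,j})$.
The generators of $\calG_V$ preserve each $D_{i,j}$ with determinant one.
Therefore $\calG_V=\prod_{i,j}\SL(D_{i,j})$.

By \cite[Theorem 16.6]{Kat04} (see also \cite{LLZ10}), the image $y_i\in M(D_{i,0})$ of Kato's zeta element has coordinates $L_p(f_i,\alpha_i)$ and $L_p(f_i,\beta_i)$ in a suitable eigenbasis of $\phi$.
It is non-zero, by \cite{Roh84} if $k_i=2$ and by the non-vanishing of the twisted $L$-values at $k_i-1$ if $k_i\geq3$ \cite{JS76}.
Twisting by $\chi^j$ replaces $\phi$ by $p^{-j}\phi$, and $\Gamma_{V_i}(s)$ by $s(s-1)\cdots(s-j+1)\Gamma_{V_i}(s-j)$.
Thus Proposition \ref{image}(2) shows that
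\[ y_{i,j}=\nabla(\nabla-1)\cdots(\nabla-j+1)\,\Tw^jy_i \]
lies in $M(D_{i,j})$.
Write $y=(y_{i,j})=\Omega_Vm$ with $m\in\calK\otimes D$.
A polynomial over $F_1$ which vanishes at $y$ vanishes on $Z_\calF m=H_\calF y$.
This orbit is dense in $\calF\otimes D$, because every $y_{i,j}$ is non-zero.
\end{proof}

\subsection{Application to Selmer groups}
\label{45}

For $j\in\Z$, let $c_j$ be the number of Hodge-Tate weights which are $\leq j$.
Cohomology groups of twists are taken with coefficients in $C$.

\begin{Theo}\label{position}
Assume $\calG_V=\SL(D)$.
Let $Y$ be a submodule of rank $r$ of the $\eta$-component of $\rH^1_\Iw(\Qp,V)$, and let $j\in\Z$.
Then, for almost all $x\in\calX_j$, the image of $Y$ in $\rH^1(\Qp,V(x^{-1}))/\rH^1_f$ spans a subspace of dimension $\min(r,c_j)$.
\end{Theo}
\begin{proof}
For almost all $x$, the fiber of $Y$ has dimension $r$ and the target has dimension $c_j$.
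Thus it suffices to prove the lower bound.
Shrinking $Y$, we may assume $1\leq r\leq c_j$, so that $j\geq0$.
Take linearly independent elements $z_1,\dots,z_r\in Y\cap\rH^1_\Iw(\Qp,V)_0$, and put
\[ E=\textstyle\bigwedge^rD,\qquad y=\calL_V(z_1)\wedge\dots\wedge\calL_V(z_r)\in M(E). \]
By Theorem \ref{regulator}(1), we have to show that $y$ has finitely many zeros on $\calX_j$.

Suppose that $y$ vanishes at distinct points $x_1,x_2,\dots$ of $\calX_j$.
Let $P$ be the set of $y'\in M(E)$ such that, for each $\tau\in\Sigma$, we have $y'(\tau x_i)=0$ for almost all $i$.
It is a $\Sigma$-stable $\calK$-subspace.
For fixed $\tau$ and large $i$, the points $\tau x_i$ and $x_i$ are conjugate over $L$.
Since $y$ is defined over $L$, we have $0\neq y\in P$.

By descent, $\calF\cdot P=\calF\otimes W$ for a subspace $W\subseteq F_0\otimes E$.
It is stable under $H=\SL(D)$ by Proposition \ref{torsor}(2) and Theorem \ref{main}.
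Since $E$ is irreducible, we obtain $P=M(E)$.
Hence all the $r\times r$ minors of $\Omega$ vanish at $x_i$ for large $i$.
But $\Omega(x_i)$ has rank $c_j\geq r$ for large $i$ by Proposition \ref{image}(1), a contradiction.
\end{proof}

Let $S$ be a finite set of primes containing $p$, and $G_S$ the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$.

\begin{Coro}\label{selmer}
Let $U$ be an $L$-representation of $G_S$ which is crystalline at $p$, has pairwise distinct Hodge-Tate weights, and is absolutely irreducible on the inertia group at $p$.
Assume that the $\eta$-component of $\rH^2_\Iw(G_S,U)$ and the $\eta^{-1}$-component of $\rH^2_\Iw(G_S,U^*(1))$ are torsion.
Then, for every $j\in\Z$ and almost all $x\in\calX_j$,
\[ \dim\rH^1_f(\Q,U(x^{-1}))=\max(0,\,d^--c_j), \]
where $d^-$ is the multiplicity of $-1$ as an eigenvalue of complex conjugation on $U(x^{-1})$.
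\end{Coro}
\begin{proof}
After a Tate twist, we may assume that the weights are non-negative.
By the Euler characteristic formula, the $\eta$-component of $\rH^1_\Iw(G_S,U)$ has rank $d^-$.
The local Iwasawa cohomology at the primes $l\neq p$ is torsion.
Thus, by Poitou-Tate duality and the assumption on $U^*(1)$, localization at $p$ has torsion kernel.
For almost all $x$, the space $\rH^1(G_S,U(x^{-1}))$ is the fiber of $\rH^1_\Iw(G_S,U)$ and has dimension $d^-$, and $\rH^1(\Q_l,U(x^{-1}))=0$ for $l\in S\setminus\{p\}$.
The assertion follows from Theorem \ref{position} and Proposition \ref{compute}(3).
\end{proof}

The torsion assumption is the weak Leopoldt conjecture.
We can verify it in the following case.

\begin{Coro}
Let $f$ be a newform as in subsection \ref{44} satisfying \eqref{nonord}, let $m\geq1$ be odd, and put $U=\Sym^{2m}V_f\otimes(\det V_f)^{-m}$.
Take $\eta=1$.
Then, for each $j\geq0$, we have $\rH^1_f(\Q,U(x^{-1}))=0$ for almost all $x\in\calX_j$.
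In particular, $\dim\rH^1_f(\Q_n,U)$ is bounded as $\Q_n$ runs over the layers of the cyclotomic $\Zp$-extension of $\Q$.
\end{Coro}
\begin{proof}
By Lemma \ref{modular}, the form $f$ has no complex multiplication, and $U$ satisfies the local hypotheses of Corollary \ref{selmer}.
By \cite{NT21}, the representation $\Sym^mV_f$ is automorphic.
Hence a twist $\rho$ of its restriction to an imaginary quadratic field $K$ is attached to a regular algebraic, conjugate self-dual cuspidal representation.
For such $\rho$, Newton and Thorne \cite{NT23}, \cite{Tho22} proved $\rH^1_f(\Q,\mathrm{ad}\,\rho)=0$, provided that $\rho$ is irreducible over $K(\mu_{p^\infty})$.
This condition holds by Lemma \ref{modular}.
The $G_\Q$-module $\mathrm{ad}\,\rho$ has as a direct summand the Lie algebra of the invariant symplectic form on $\Sym^mV_f$, and this Lie algebra has $U$ as a direct summand.
Thus $\rH^1_f(\Q,U)=0$.

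The tangent space of $U$ at $p$ and the subspace fixed by complex conjugation both have dimension $m$.
By Poitou-Tate duality, we also get $\rH^1_f(\Q,U^*(1))=0$.
Moreover, $U$ and $U^*(1)$ have no $G_\Qp$-invariants.
Let $\iota:\mathrm{Spec}\,\Z[1/S]\to\mathrm{Spec}\,\Z[1/p]$ be the inclusion.
By duality again,
\[ \rH^2(\Z[1/p],\iota_*U)=\rH^2(\Z[1/p],\iota_*U^*(1))=0. \]
The cyclotomic tower is unramified outside $p$, so these groups are the fibers at the trivial character of the corresponding Iwasawa modules.
Hence those modules are torsion on the branch $\eta=1$.
They differ from the modules $\rH^2_\Iw(G_S,-)$ by torsion local terms.
Thus Corollary \ref{selmer} applies, with $d^-=m+1$ and $c_j\geq m+1$ for $j\geq0$.
The last assertion is the case $j=0$, by Shapiro's lemma.
\end{proof}

\begin{thebibliography}{vdPS97}

\bibitem[BB08]{BB08} D. Benois and L. Berger, \emph{Th\'eorie d'Iwasawa des repr\'esentations cristallines II}, Comment. Math. Helv. 83 (2008).

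\bibitem[Ber05]{Ber05} L. Berger, \emph{Repr\'esentations de de Rham et normes universelles}, Bull. Soc. Math. France 133 (2005).

\bibitem[BL17]{BL17} K. B\"uy\"ukboduk and A. Lei, \emph{Integral Iwasawa theory of Galois representations for non-ordinary primes}, Math. Z. 286 (2017).

\bibitem[Col98]{Col98} P. Colmez, \emph{Th\'eorie d'Iwasawa des repr\'esentations de de Rham d'un corps local}, Ann. of Math. 148 (1998).

\bibitem[CF00]{CF00} P. Colmez and J.-M. Fontaine, \emph{Construction des repr\'esentations $p$-adiques semi-stables}, Invent. Math. 140 (2000).

\bibitem[IN23]{IN23} T. Ishida and K. Nakamura, \emph{Local $\varepsilon$-conjecture and $p$-adic differential equations}, arXiv preprint (2023).

\bibitem[JS76]{JS76} H. Jacquet and J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976).

\bibitem[Kat04]{Kat04} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

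\bibitem[Katz90]{Katz90} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton, 1990.

\bibitem[Lec53]{Lec53} C. Lech, \emph{A note on recurring series}, Ark. Mat. 2 (1953).

\bibitem[LLZ10]{LLZ10} A. Lei, D. Loeffler and S. L. Zerbes, \emph{Wach modules and Iwasawa theory for modular forms}, Asian J. Math. 14 (2010).

\bibitem[LLZ11]{LLZ11} A. Lei, D. Loeffler and S. L. Zerbes, \emph{Coleman maps and the $p$-adic regulator}, Algebra Number Theory 5 (2011).

\bibitem[LP20]{LP20} A. Lei and G. Ponsinet, \emph{On the Mordell-Weil ranks of supersingular abelian varieties in cyclotomic extensions}, Proc. Amer. Math. Soc. Ser. B 7 (2020).

\bibitem[LVZ15]{LVZ15} D. Loeffler, O. Venjakob and S. L. Zerbes, \emph{Local epsilon isomorphisms}, Kyoto J. Math. 55 (2015).

\bibitem[LZ14]{LZ14} D. Loeffler and S. L. Zerbes, \emph{Iwasawa theory and $p$-adic $L$-functions over $\Z_p^2$-extensions}, Int. J. Number Theory 10 (2014).

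\bibitem[Nak14]{Nak14} K. Nakamura, \emph{Iwasawa theory of de Rham $(\phi,\Gamma)$-modules over the Robba ring}, J. Inst. Math. Jussieu 13 (2014).

\bibitem[NT21]{NT21} J. Newton and J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES 134 (2021).

\bibitem[NT23]{NT23} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Pap08]{Pap08} M. Papanikolas, \emph{Tannakian duality for Anderson-Drinfeld motives and algebraic independence of Carlitz logarithms}, Invent. Math. 171 (2008).

\bibitem[Per90]{Per90} B. Perrin-Riou, \emph{Th\'eorie d'Iwasawa $p$-adique locale et globale}, Invent. Math. 99 (1990).

\bibitem[Per94]{Per94} B. Perrin-Riou, \emph{Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques sur un corps local}, Invent. Math. 115 (1994).

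\bibitem[Per00]{Per00} B. Perrin-Riou, \emph{Repr\'esentations $p$-adiques et normes universelles I. Le cas cristallin}, J. Amer. Math. Soc. 13 (2000).

\bibitem[Pol03]{Pol03} R. Pollack, \emph{On the $p$-adic $L$-function of a modular form at a supersingular prime}, Duke Math. J. 118 (2003).

\bibitem[Roh84]{Roh84} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984).

\bibitem[Saa72]{Saa72} N. Saavedra Rivano, \emph{Cat\'egories tannakiennes}, Lecture Notes in Math. 265, Springer, 1972.

\bibitem[Spr12]{Spr12} F. Sprung, \emph{Iwasawa theory for elliptic curves at supersingular primes: a pair of main conjectures}, J. Number Theory 132 (2012).

\bibitem[Tho22]{Tho22} J. Thorne, \emph{On the vanishing of adjoint Bloch-Kato Selmer groups of irreducible automorphic Galois representations}, Pure Appl. Math. Q. 18 (2022).

\bibitem[vdPS97]{vdPS97} M. van der Put and M. Singer, \emph{Galois theory of difference equations}, Lecture Notes in Math. 1666, Springer, 1997.

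\end{thebibliography}

\end{document}
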